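\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Point singularities of $Spin(7)$-instantons on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sequence of $Spin(7)$-instantons may converge to a connection with non-removable singularities, and a compactification of the moduli space has to allow for such limits.

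The simplest possible singularity is an isolated conical point. Such points occur on flat space and on Calabi--Yau four-folds. To our knowledge, none had been found on a compact manifold with holonomy $Spin(7)$.

We construct $Spin(7)$-instantons with exactly one non-removable singular point on compact manifolds with holonomy $Spin(7)$. We also construct sequences of smooth irreducible instantons which develop such a point without losing energy. Both phenomena persist under every small perturbation of the $Spin(7)$-structure.
\end{abstract}

\section{Introduction}

The subject of this article is the existence of point singularities of $Spin(7)$-instantons. We construct them on some of Joyce's compact 8-manifolds with holonomy $Spin(7)$, and we show that they arise as limits of smooth instantons.

Donaldson and Thomas \cite{DT} proposed to define invariants of manifolds with special holonomy from moduli spaces of instantons (see also \cite{DS}). A basic difficulty is compactness. By work of Uhlenbeck, Nakajima \cite{Na} and Tian \cite{Ti}, a sequence of instantons with bounded energy has a subsequence which converges away from a closed set. Two things may happen on this set:
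\begin{enumerate}
\item[(I)] energy may be lost along a calibrated current of codimension four;
\item[(II)] the limit may have singularities which no gauge transformation removes.
\end{enumerate}

On K\"ahler manifolds, singularities of type (II) come from reflexive sheaves. They were studied by Bando--Siu \cite{BS}, Jacob--S\'a Earp--Walpuski \cite{JSW} and Chen--Sun \cite{CS}, and their formation by Li \cite{Li} and Chen \cite{Ch}. On $\R^8$, the instanton of Fairlie--Nuyts \cite{FaNu} and Fubini--Nicolai \cite{FuNi} can be rescaled to a cone. A deformation theory of instantons with isolated conical singularities was developed by Wang \cite{W1} for $G_2$-manifolds and by Sol\'e-Farr\'e for $G_2$- and $Spin(7)$-manifolds. Gutwein--Wang \cite{GW} give an account of this work, and extend it in dimension six by letting the singular points move.

Instantons on compact manifolds with holonomy $Spin(7)$ were constructed by Lewis \cite{Le}, Tanaka \cite{Ta} and Galdeano--Platt--Tanaka--Wang \cite{GPTW}. All of these are smooth. As far as we know, it has remained open whether an instanton on such a manifold can have an isolated non-removable singularity, and whether smooth instantons can degenerate to one.

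We answer both questions affirmatively (Theorem \ref{main} and Corollary \ref{cor}). We find a compact 8-manifold $M$ and an open set of $Spin(7)$-structures on it, containing structures with holonomy $Spin(7)$, such that each structure in this set admits
\begin{enumerate}
\item[(a)] a $U(3)$-instanton with exactly one singular point, at which it is modelled on the Fubini--Study connection of $T\PP^3$;
\item[(b)] a sequence of smooth irreducible $U(4)$-instantons which converges, with no loss of energy, to an instanton with exactly one non-removable singular point.
\end{enumerate}
Thus (II) occurs without (I), and a small perturbation of the $Spin(7)$-structure does not prevent it. Our method does not apply to the corresponding questions on compact $G_2$-manifolds.

The singularity comes from a reflexive sheaf on the crepant resolution of $\C^4/\Z_4$ which is trivial outside the exceptional divisor. We glue it to a trivial bundle. The scheme of gluing Hermitian--Einstein connections on ALE spaces into Joyce's manifolds is due to Tanaka \cite{Ta}. We also take from \cite{Ta} the use of logarithmic cut-off functions and of a relaxed gauge condition in this setting. As in \cite{GW}, we treat the position and the rotation of the singularity as unknowns. The main new steps are the determination of the homogeneous deformations of the cone (Proposition \ref{rates}), and the proof that no obstruction remains once these unknowns are included (Proposition \ref{ontoW}).

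Section 2 recalls the manifolds. Section 3 introduces the instanton equation and analyses its linearization on the cone. In Section 4 we construct two model connections and an approximate solution. Section 5 produces a uniformly bounded right inverse of the linearization. The main theorem is proved in Section 6, and Section 7 gives an example with holonomy $Spin(7)$.

\paragraph{Notations.}
We write $x$ for the coordinate on $\C^4=\R^8$, and $r=|x|$. A bound $O(r^\lambda)$ includes the bounds $O(r^{\lambda-j})$ on the $j$-th derivatives. The parameters $T$, $\varepsilon$ and $s$ are introduced in Sections 2.3 and 4.2. Constants $C$ do not depend on them, and $o(1)$ tends to zero as $T\to\infty$ and $s\to0$.

\section{Joyce's manifolds}

The references for this section are \cite{J1} and \cite[Chapters 13 and 15]{J2}.

\subsection{$Spin(7)$-manifolds}

Let $\omega_0$ and $\theta_0$ be the standard K\"ahler form and holomorphic volume form of $\C^4$. The stabilizer of $\Omega_0=\frac12\omega_0^2+\mathrm{Re}\,\theta_0$ in $GL(8,\R)$ is $Spin(7)$. A \emph{$Spin(7)$-structure} is a four-form which is linearly equivalent to $\Omega_0$ at each point. It determines a metric. It is \emph{torsion-free} if it is closed, and then it is parallel and the metric is Ricci-flat. On a compact manifold $M$, a torsion-free structure has holonomy $Spin(7)$ exactly when $\pi_1(M)=1$ and $\hat A(M)=1$ \cite[Theorem 10.6.8]{J2}.

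\subsection{Ingredients}

\paragraph{(A) The orbifold.}
Let $Y$ be a compact Calabi--Yau four-orbifold with holonomy $SU(4)$, whose singular points are modelled on $\C^4/\Z_4$, where $\Z_4$ acts by scalars. Let $\sigma$ be an anti-holomorphic involution which preserves its $Spin(7)$-structure. We assume that every fixed point of $\sigma$ is singular, and that $\sigma$ exchanges at least one pair of singular points.

The quotient $Z=Y/\langle\sigma\rangle$ has a torsion-free structure $\Omega_Z$. An exchanged pair gives a singular point of type $\C^4/\Z_4$. A fixed point gives one of type $\R^8/\Gamma_8$, where $\Gamma_8$ has order 8. The parallel two-forms on $Y$ are the multiples of the K\"ahler form, and $\sigma$ changes their sign. Hence $Z$ has no non-zero parallel two-form.

\paragraph{(B) The ALE manifolds.}
Joyce constructed two ALE $Spin(7)$-manifolds $X_1,X_2$ asymptotic to $\R^8/\Gamma_8$. For $\C^4/\Z_4$ we use the crepant resolution
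\[
W=\{(z_0,z_1,z_2,z_3,y)\in\C^5: z\neq0\}/\C^*,\qquad\text{with weights }(1,1,1,1,-4),
\]
and Calabi's Ricci-flat K\"ahler metric. We write $\Omega_W$ for its $Spin(7)$-structure. On each ALE manifold $R\ge1$ denotes a radius function, and the structure is $\Omega_0+O(R^{-8})$.

The manifold $W$ is the total space of $\cO_{\PP^3}(-4)$. Let $\cO(k)$ denote the pull-back of $\cO_{\PP^3}(k)$. Then $z_i$ is a section of $\cO(1)$, and $y$ is a section of $\cO(-4)$ which vanishes on the exceptional divisor. Since $W$ is proper over a Stein space, Grauert's comparison theorem shows that $H^q(W,\cO(k))$, for $q>0$, vanishes if $H^q(\PP^3,\cO(k+4j))=0$ for all $j\geq 0$. Thus
\begin{equation}\label{coh}
H^1(W,\cO(k))=H^2(W,\cO(k))=0\ \text{ for all }k,\qquad H^3(W,\cO(k))=0\ \text{ for }k\ge-3 .
\end{equation}

Put $p=[1,0,0,0,0]$ and $W^*=W\setminus\{p\}$. After scaling the metric, we have holomorphic normal coordinates $x$ centred at $p$, defined for $r<3$, in which $\Omega_W=\Omega_0+O(r^2)$. Let $U=\{r\le1\}$.

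\subsection{The $Spin(7)$-structures}

We obtain a compact manifold $M$ by resolving each singular point of $Z$ with $W$, $X_1$ or $X_2$. We single out one copy of $W$, so that $U\subset M$. We use the following theorem.

\begin{theorem}[{\cite[Theorem 13.6.1, Proposition 13.7.1]{J2}}]\label{joyce}
Given $K>0$, there is $K'>0$ such that the following holds for small $t>0$. Let $\Omega$ be a $Spin(7)$-structure on a compact manifold, with injectivity radius at least $t/K$ and curvature at most $Kt^{-2}$. Suppose that $\Omega+\phi$ is closed, where $\|\phi\|_{L^2}\le Kt^{13/3}$ and $\|d\phi\|_{L^{10}}\le Kt^{7/5}$. Then there is a torsion-free $\tilde\Omega$ with $\|\tilde\Omega-\Omega\|_{C^0}\le K't^{1/3}$ and $\|\nabla(\tilde\Omega-\Omega)\|_{L^{10}}\le K't^{2/15}$.
\end{theorem}

Following \cite[Section 15.2]{J2}, we shrink the ALE manifolds by a factor $t$ and interpolate between the closed four-forms at distance about $t^{4/5}$ from the singular points. We then project to the nearest $Spin(7)$-structure. This step is local, and works in the same way for $W$ as for $X_1$ and $X_2$ (compare \cite[Section 7]{Ta}). On the interpolation annuli, both forms differ from $\Omega_0$ by $O(t^{8/5})$ in the scale-invariant sense. Therefore $\|\phi\|_{L^2}\le Ct^{24/5}$ and $\|d\phi\|_{L^{10}}\le Ct^{36/25}$, and Theorem \ref{joyce} applies.

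It is convenient to enlarge all lengths by $T=1/t$, so that the ALE pieces have unit size. We obtain a structure $\Omega_T$ on $M$ with these properties:
\begin{itemize}
\item it equals the ALE structure on $\{R\le T^{1/5}\}$, and $T^4\Omega_Z$ outside $\{R\le2T^{1/5}\}$;
\item on $\{R\le T^{3/4}\}$, its difference from the ALE structure is $o(1)$, and so is $R$ times the derivative of this difference.
\end{itemize}
We also obtain a torsion-free structure $\tilde\Omega_T$ with
\begin{equation}\label{tf}
\|\tilde\Omega_T-\Omega_T\|_{C^0}+\|\nabla(\tilde\Omega_T-\Omega_T)\|_{L^{10}}\le CT^{-1/3}.
\end{equation}
From now on, norms on $M$ are taken with respect to $\Omega_T$.

We say that a smooth $Spin(7)$-structure $\Omega$ is \emph{$\varepsilon$-close} to $\Omega_T$ if
\[
\|\Omega-\Omega_T\|_{C^0(M)}+\|\Omega-\Omega_W\|_{C^3(U)}<\varepsilon .
\]
This is an open condition.

\begin{lemma}\label{close}
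For each $\varepsilon>0$ and all sufficiently large $T$, some torsion-free structure is $\varepsilon$-close to $\Omega_T$.
\end{lemma}

\begin{proof}
By \eqref{tf}, the metrics $\tilde g_T$ converge to Calabi's metric in $W^{1,10}$ on $\{r\le2\}$. The coordinates $x$ are harmonic for the limit. Let $x_T$ be the $\tilde g_T$-harmonic functions on this ball with the same boundary values. Since $10>8$, the $L^{10}$ theory gives $x_T\to x$ in $W^{2,10}\subset C^1$.

In the coordinates $x_T$, the equation $\mathrm{Ric}(\tilde g_T)=0$ is elliptic, so the metrics converge smoothly in the interior. The parallel forms $\tilde\Omega_T$ then do so too. Cutting off $x_T-x$ outside $U$ gives a diffeomorphism of $M$ which is $C^1$-close to the identity. We push $\tilde\Omega_T$ forward by it.
\end{proof}

\section{$Spin(7)$-instantons}

\subsection{The equation and its linearization}

A $Spin(7)$-structure $\Omega$ splits the two-forms as $\Lambda^2_7\oplus\Lambda^2_{21}$. A unitary connection $A$ is an \emph{$\Omega$-instanton} if $\pi_7^\Omega F_A=0$. The projection $\pi_7^\Omega$ depends only on the pointwise value of $\Omega$. The gauge-fixed linearization
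\[
L_A=(d_A^*,\pi_7d_A):\Omega^1(\mathfrak u(E))\to\Omega^0(\mathfrak u(E))\oplus\Omega^2_7(\mathfrak u(E))
\]
is a twisted Dirac operator, up to constant factors on the two summands \cite{RC}.

On a Calabi--Yau four-fold, a connection with $F_A^{0,2}=0$ and $\Lambda F_A=0$ is an instanton. We call such a connection \emph{Hermitian--Einstein}. In this case the complexifications of $L_A$ and $L_A^*$ are identified, again up to constant factors, with
\[
D=\db+\db^*
\]
acting on $\End E$-valued $(0,q)$-forms of odd and of even degree respectively. The degree two part of an even form corresponds to the part of $\Lambda^2_7$ orthogonal to the K\"ahler form. The operator $D^2$ preserves degrees. In degrees $0$ and $4$ it is a multiple of $\nabla_A^*\nabla_A$, because $\Lambda F_A=0$.

\subsection{The Fubini--Study cone}

Let $Q=T\PP^3(-1)$. Its pull-back $\cQ$ to $\C^4\setminus\{0\}$ is given by
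\begin{equation}\label{euler}
0\to\cO\xrightarrow{\ x\ }\cO^4\to\cQ\to0 .
\end{equation}
Let $H_\diamond$ be $r^{2/3}$ times the quotient metric, and let $A_\diamond$ be its Chern connection. The determinant of $H_\diamond$ is constant, and the curvature $F_\diamond$ is the pull-back of the trace-free part of the curvature of $T\PP^3$. So $A_\diamond$ is Hermitian--Einstein, is pulled back from $S^7$, and has holonomy $SU(3)$.

The frame bundle of $\cQ|_{S^7}$ is $U(4)\to S^7$. As $\pi_6(U(4))=0$ and $\pi_6(U(3))=\Z_6$, it is non-trivial.

An $\Omega$-instanton $A$ defined on a punctured neighbourhood of a point $q$ has a \emph{conical singularity modelled on $A_\diamond$} if
\[
A=A_\diamond+O(r^{\delta-1})\qquad\text{for some }\delta>0,
\]
in some unitary gauge and in some coordinates centred at $q$ with $\Omega(q)=\Omega_0$. We use the same term for the model $A_\diamond\oplus d$, where $d$ is the trivial connection of rank one. In both cases $r^2|F_A|$ tends to a positive constant. So the energy near $q$ is finite, and the singularity is not removable.

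\subsection{Homogeneous solutions on the cone}

The bundle $\End(\cQ\oplus\cO)$ is a sum of pull-backs of the bundles
\[
V=\cO,\quad Q,\quad Q^*,\quad \End_0Q .
\]
A solution of $D\psi=0$ on the cone has \emph{rate} $\lambda$ if it is $r^\lambda$ times a radially parallel section. Rates are real and discrete, and there are no logarithmic terms, since the Dirac operator on $S^7$ is self-adjoint. Clifford multiplication by $dr$ identifies, over $S^7$, the odd solutions of rate $\lambda$ with the even solutions of rate $-7-\lambda$. Hence the pairing
\begin{equation}\label{pair}
\int_{S^7}\langle u,dr\cdot a\rangle
\end{equation}
between these two spaces is non-degenerate.

Let $\mathfrak m$ be the orthogonal complement of $\mathfrak{su}(4)$ in $\mathfrak{spin}(7)$. It has dimension 6 and consists of complex anti-linear maps. We regard $\bar x/r^2$ as a left inverse of the first map in \eqref{euler}. Then $\beta=\db(\bar x/r^2)$ is a $(0,1)$-form with values in $\cQ^*$.

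The next computation is analogous to that of Wang \cite{W2} for cones over $\PP^2$.

\begin{proposition}\label{rates}
The odd solutions with rate in $(-5,-1]$ are spanned by the following:
\begin{itemize}
\item rate $-1$: the forms $\iota_{bx}F_\diamond$ with $b\in\mathfrak m$;
\item rate $-2$: the forms $\iota_vF_\diamond$ with $v\in\R^8$;
\item rate $-7/3$: the form $\beta$, and its conjugate with values in $\cQ$.
\end{itemize}
The even solutions with rate in $[-6,-2)$ have rate $-6$, $-5$ or $-14/3$, and are of pure degree two.
\end{proposition}

\begin{proof}
\emph{Separation of variables.}
We normalize the metrics so that $|d\bar x_i|=1$ and $S^7\to\PP^3$ is a Riemannian submersion. Put $\vartheta=\db\log r^2$, so that $|\vartheta|=1/r$. Let $u$ be a $(0,q)$-form on $\PP^3$ with values in $V(k)$, and let $k'$ be the slope of $V(k)$. We view $u$ as a form on the cone, homogeneous of degree $k$ under $\C^*$. Its length there is $r^{k'-q}|u|$.

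Put $n=k'-q+3$, and write $\db_P$ for the operator on $\PP^3$. Then
\begin{align*}
\db(r^{2\ell}u)&=r^{2\ell}(\ell\,\vartheta\wedge u+\db_Pu), &
\db(r^{2\ell}\vartheta\wedge u)&=-r^{2\ell}\vartheta\wedge\db_Pu,\\
\db^*(r^{2\ell}u)&=r^{2\ell-2}\db_P^*u, &
\db^*(r^{2\ell}\vartheta\wedge u)&=-r^{2\ell-2}\big((\ell+n)u+\vartheta\wedge\db_P^*u\big).
\end{align*}
The second line follows from the first by integrating by parts against $r^7dr$. We expand a solution in Fourier modes along the Hopf fibres, and then use the Hodge decomposition on $\PP^3$.

Let $u$ be a coexact eigenform with eigenvalue $\mu>0$, and put $u'=\mu^{-1/2}\db_Pu$. A non-zero combination of $r^{2\ell}u'$ and $r^{2\ell}\vartheta\wedge u$ lies in $\ker D$ exactly when $\ell(\ell+n)=\mu$. The same is true of $r^{2\ell}u$ and $r^{2\ell+2}\vartheta\wedge u'$. With $\nu=(n^2+4\mu)^{1/2}$, we obtain the first two rows of the following list of all solutions. The other two rows come from harmonic $u$.
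\[
\begin{array}{l|l|l}
u & \text{degree} & \text{rate}\\ \hline
\text{coexact} & q+1 & -4\pm\nu\\
\text{coexact} & q\text{ and }q+2 & -3\pm\nu\\
\text{harmonic} & q & k'-q\\
\text{harmonic} & q+1 & -7-(k'-q)
\end{array}
\]

\emph{Harmonic forms.}
By Bott's theorem \cite{Bo}, $H^0(V(k))\ne0$ implies $k'\ge0$, and $H^3(V(k))\neq0$ implies $k'\le-4$. These groups give no rates in $(-7,0)$. The only other non-zero groups are
\begin{gather*}
H^1(\End_0Q(-1))\cong H^2(\End_0Q(-3))\cong\C^4,\\
H^1(Q^*(-1))\cong H^2(Q(-3))\cong\C .
\end{gather*}
The first pair gives 8 odd solutions of rate $-2$, and even solutions of rate $-5$. The second pair gives $\beta$ and its conjugate, of rate $-7/3$, and even solutions of rate $-14/3$. These even solutions have degree two.

\emph{Coexact forms with $q=0,2$.}
If $q=0$ and $\ell(\ell+n)=\mu$, then $r^{2\ell}u$ is a harmonic section of rate $-3\pm\nu$. So $u$ is an eigensection of $\nabla^*\nabla$ on $S^7$ with eigenvalue $\nu^2-9$. It is not parallel, and hence $\nu>3$. Serre duality on $\PP^3$ exchanges $q=2$ with $q=0$ and $n$ with $-n$, so $\nu>3$ for $q=2$ too. These forms give no rates in the ranges considered.

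\emph{Coexact forms with $q=1$.}
Let $\varpi_0\in\Z^4$ be the weight of the irreducible $U(4)$-homogeneous bundle $V(k)$, and put $\mathbf d=(3,2,1,0)$. By Kostant's formula \cite{Ko}, the $\db_P$-Laplacian acts on the isotypic component of highest weight $\varpi$ by
\[
\mu=\tfrac12\big(|\varpi+\mathbf d|^2-|\varpi_0+\mathbf d|^2\big).
\]
The normalization can be checked on harmonic polynomials of bidegree $(k+\ell,\ell)$, for which both sides equal $\ell(\ell+k+3)$. The entries of $\varpi$ and $\varpi_0$ have the same sum, so $\mu$ is an integer. Therefore
\[
\nu^2=(k'+2)^2+4\mu\ge4,
\]
with equality only if $k'=-2$ and $\mu=1$. Only the case of equality contributes to the ranges considered. It gives odd solutions of rate $-1$, and solutions of degree two and rate $-6$.

Suppose that $k'=-2$. Then $\varpi_0+\mathbf d$ is $(1,2,1,0)$ for $V=\cO$, and $(1,3,1,-1)$ for $V=\End_0Q$. The squared lengths are 6 and 12. The vector $\varpi+\mathbf d$ is a strictly decreasing integer vector with sum 4. The unique shortest such vector is $(3,2,0,-1)$, of squared length 14. So $\mu=1$ forces $V=\End_0Q$, and forces $\varpi$ to be the six-dimensional representation.

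Under $SU(3)$ this representation is $\mathbf3\oplus\bar{\mathbf3}$, whereas $\mathbf3\otimes\mathbf8=\mathbf3\oplus\bar{\mathbf6}\oplus\mathbf{15}$. By Frobenius reciprocity it occurs at most once among the $(0,1)$-forms. Hence the odd solutions of rate $-1$ form a space of dimension at most 6.

\emph{Identification of the solutions.}
The vector fields $\Xi=v$ and $\Xi=bx$ preserve $\Omega_0$, so $\pi_7d_{A_\diamond}\iota_\Xi F_\diamond=0$. The form $\iota_\Xi F_\diamond$ is also coclosed, because $A_\diamond$ is Yang--Mills and $F_\diamond$ is orthogonal to $d\Xi^\flat$, which has type $(2,0)+(0,2)$. The kernel of $F_\diamond$ at $x$ is $\C x$, and $bx$ is orthogonal to $\C x$. So these forms span spaces of dimensions 8 and 6, as required.
\end{proof}

\section{Approximate solutions and the error}

\subsection{Ingredients}

Both model connections come from the following lemma. This method of solving the Hermitian--Einstein equation on a non-compact manifold goes back to Bando \cite{Ba}; see also \cite{Li}.

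\begin{lemma}\label{HE}
Let $H_0$ be a Hermitian metric on a holomorphic bundle of rank $N$ over $W^*$ or $\C^4$. Suppose that $|\Lambda F_{H_0}|$ is bounded, and that its Green potential $\varphi\geq 0$ is bounded. Then there is a Hermitian--Einstein metric $H=H_0e^h$ with $|h|^2\le C\varphi$.
\end{lemma}

\begin{proof}
Exhaust the manifold by compact domains with smooth boundary. On each of them, Donaldson \cite[Theorem 1]{Do} gives a metric $H_0e^h$ with $\Lambda F=0$ and $h=0$ on the boundary. We have $\Delta\log\tr e^{\pm h}\ge-C|\Lambda F_{H_0}|$ (see \cite{Si}). The maximum principle gives $\log(\tr e^{\pm h}/N)\le C\varphi$. Hence
\[
|h|^2\le\tr e^h+\tr e^{-h}-2N\le C\varphi .
\]
By the interior estimate of Bando--Siu (\cite[Proposition 1]{BS}, \cite[Theorem C.1]{JW}), a bound on $h$ gives bounds on all its derivatives on smaller balls. So a subsequence converges smoothly.
\end{proof}

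In both applications, $H_0$ has bounded geometry on annuli after rescaling. The same interior estimate then shows that $h=O(1)$, with all derivatives, at each end. By interpolation, a polynomial decay rate for $|h|$ passes to the derivatives with an arbitrarily small loss. We conjugate the Chern connection of $H$ by $e^{h/2}$, so that it is unitary for $H_0$.

\paragraph{(A) The singular connection on $W$.}
Put $\cA=\cO(-1)$ and $\cB=\cO^3\oplus\cO(-5)$. The map $j=(z_1,z_2,z_3,y):\cA\to\cB$ vanishes only at $p$, and does so transversally. Define a bundle of rank three on $W^*$ by
\begin{equation}\label{defE}
0\to\cA\xrightarrow{\ j\ }\cB\to\cE\to0 .
\end{equation}
Where $y\ne0$, the map $\cO^3\to\cE$ is an isomorphism. On $U$ we can trivialize $\cA$ and $\cB$ so that $j=x$, and then $\cE=\cQ$.

Let $H_0$ equal $H_\diamond$ on $U$, and equal the flat metric of $\cO^3$ outside a compact set. Then $\Lambda F_{H_0}$ is bounded and vanishes near infinity, so $\varphi$ is bounded and decays like $R^{-6}$. Lemma \ref{HE} gives a metric $H$, with $h=O(R^{-2})$ at infinity and $F_H=O(r^{-2})$ at $p$.

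The function $\tr h$ is bounded and harmonic on $U\setminus\{p\}$, so it extends smoothly. After multiplying the identification $\cE=\cQ$ by a constant, we may assume that it vanishes at $p$. For the trace-free part we use \cite[Theorem 2.5]{JSW}. It states that a finite-energy Hermitian--Einstein metric on the cone over a stable bundle, with the same determinant as the conical metric, differs from the conical metric by a factor $1+O(r^\gamma)$ for some $\gamma>0$. Hence $h=O(r^\gamma)$.

We obtain a Hermitian--Einstein connection $A_W$ with
\begin{equation}\label{AW}
A_W=A_\diamond+O(r^{\gamma-1})\ \text{ at }p,\qquad A_W=d+O(R^{-3})\ \text{ at infinity}.
\end{equation}
We may assume that $\gamma\le\frac12$.

\paragraph{(B) The smooth connection on $\C^4$.}
Consider the trivial bundle $\cO^4$. For $r\ge1$, define $H_0$ by making the splitting $\C x\oplus x^\perp$ orthogonal, giving $x$ length one, and giving $x^\perp\cong\cQ$ the metric $H_\diamond$. Extend $H_0$ smoothly over the unit ball.

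The second fundamental form of \eqref{euler} is $-\beta=O(r^{-7/3})$. So $\Lambda F_{H_0}=O(r^{-10/3})$, and $\varphi$ decays like $r^{-4/3}$. Lemma \ref{HE} gives a smooth Hermitian--Einstein connection $A_1$ on $\C^4$ with
\begin{equation}\label{A1}
A_1=(A_\diamond\oplus d)+O(r^{-1-\gamma})\quad\text{at infinity}.
\end{equation}

This connection is irreducible. Indeed, a non-trivial parallel splitting would converge at infinity to a parallel splitting of $A_\diamond\oplus d$, that is, to $\cQ\oplus\cO$. Then $\cQ|_{S^7}$ would extend over the ball, which is impossible.

\subsection{Approximate solutions}

For small $s>0$ we define a connection $A=A_{T,s}$ of rank four on $M$. It equals
\begin{itemize}
\item the pull-back of $A_1$ by $x\mapsto x/s$ on $\{r\le\sqrt s\}\subset U$;
\item $A_W\oplus d$ on the part of $W$ where $r\ge2\sqrt s$ and $R\le\sqrt T$;
\item the trivial connection outside the part $\{R\le2\sqrt T\}$ of $W$.
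\end{itemize}
On the two remaining annuli we interpolate linearly, using \eqref{AW} and \eqref{A1}. The isomorphism class of the bundle does not depend on $s$.

We also allow $s=0$. In this case we omit the first piece and the summand $d$, and obtain a connection of rank three on $M\setminus\{p\}$. The arguments of Sections 4.3--6.1 cover both cases. For $s=0$, one omits everything that refers to $\C^4$.

\subsection{The error}

Fix $\delta\in(0,\gamma)$ so small that the cone has no odd solution with rate in $(-1,\delta-1]$. We use two positive functions $\rho$ and $\kappa$ on $M$, specified up to uniformly bounded factors:
\begin{itemize}
\item on $U$, we take $\rho=(r^2+s^2)^{1/2}$ and $\kappa=\rho^\delta$;
\item outside $U$, we take $\kappa=1$, with $\rho=R$ on the ALE pieces and the necks, and $\rho=T$ on the rest.
\end{itemize}
Define
\begin{equation}\label{norms}
\|f\|_0=\Big(\int|\kappa^{-1}\rho^2f|^{10}\rho^{-8}\,d\mathrm{vol}\Big)^{1/10},\qquad
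\|a\|_1=\|\rho^{-1}a\|_0+\|\nabla_Aa\|_0 .
\end{equation}
The Sobolev embedding on balls of radius comparable to $\rho$, together with $\kappa\le C$, gives
\begin{equation}\label{sob}
|a|\le C\kappa\rho^{-1}\|a\|_1,\qquad\|a\wedge a'\|_0\le C\|a\|_1\|a'\|_1 .
\end{equation}
We write $\pi_7$ for the projection defined by $\Omega_T$.

\begin{proposition}\label{error}
We have $\|\pi_7F_A\|_0=o(1)$. If $\tau$ is an endomorphism of $\Lambda^2$ with $|\tau|\le1$ on $M$ and $|\tau|\le r$ on $U$, then $\|\tau F_A\|_0\le C$.
\end{proposition}

\begin{proof}
We have $\rho^2|F_A|\le C$ on $U$, and $\rho^2|F_A|\le CR^{-2}$ on the rest of the support of $F_A$. Since $\delta<1$, the second assertion follows.

The form $\pi_7F_A$ is supported in three regions. The quantity $\kappa^{-1}\rho^2|\pi_7F_A|$ is bounded
\begin{itemize}
\item by $C\rho^{2-\delta}$ on $\{r\le\sqrt s\}$, because $\Omega_W-\Omega_0=O(r^2)$;
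\item by $Cs^{(\gamma-\delta)/2}$ on $\{\sqrt s\le r\le2\sqrt s\}$, by \eqref{AW} and \eqref{A1};
\item by $CR^{-2}$ on $\{T^{1/5}\le R\le2\sqrt T\}$.
\end{itemize}
Integrating proves the first assertion.
\end{proof}

\section{Linear problem}

\subsection{Moving the singular point}

The cone $A_\diamond$ is an instanton for $\Omega_0$, but not for a general nearby constant structure. We therefore normalize the $Spin(7)$-structure at $p$ by a diffeomorphism. The freedom in this normalization provides extra unknowns.

Choose a smooth map $G$ from $Spin(7)$-forms near $\Omega_0$ to $GL(8,\R)$, with $G(\Omega')^*\Omega'=\Omega_0$ and $G(\Omega_0)=1$. Choose a function $\chi$ which is supported in the interior of $U$ and equals one near $p$. Let $\Omega$ be $\varepsilon$-close to $\Omega_T$. For small $\varepsilon$ and small $\xi=(v,b)\in\R^8\oplus\mathfrak m$, the formula
\[
\Phi_\xi(x)=x+\chi(x)\big(v+G(\Omega(v))\,e^bx-x\big)
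\]
defines a diffeomorphism of $M$, supported in $U$, with
\begin{equation}\label{normal}
(\Phi_\xi^*\Omega)(p)=\Omega_0 .
\end{equation}

Put $P(\Omega')=\pi_7\circ\pi_7^{\Omega'}$. If $\Omega'$ is $C^0$-close to $\Omega_T$, then $P(\Omega')$ and $\pi_7^{\Omega'}$ have the same kernel.

In the special case $\Omega=\Omega_W$ on $U$, we have $\Phi_0=\mathrm{id}$, and the derivative of $\Phi_\xi$ at $\xi=0$ is the vector field $\Xi=\chi(v+bx)$. Let $\dot P(\xi)$ be the corresponding derivative of $P(\Phi_\xi^*\Omega_W)$. It is supported in $U$, and $|\dot P(\xi)|\le C|\xi|r$ by \eqref{normal}. For a connection $A$ we put
\[
J_A\xi=(0,\dot P(\xi)F_A).
\]
The instanton equation is invariant under diffeomorphisms. Differentiating this fact on $W^*$ gives
\begin{equation}\label{J}
J_{A_W}\xi=(0,-\pi_7d_{A_W}\iota_\Xi F_{A_W}).
\end{equation}

\subsection{Surjectivity on the model spaces}

We use the norms \eqref{norms} on the model spaces, with the following weights:
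\begin{itemize}
\item on $\C^4$, $\rho=(1+r^2)^{1/2}$ and $\kappa=\rho^\delta$;
\item on $W^*$, $\rho=r$ and $\kappa=r^\delta$ near $p$, while $\rho=R$ and $\kappa=1$ near infinity;
\item on the other ALE pieces, $\rho=R$ and $\kappa=1$;
\item on $Z$, $\rho$ is comparable to the distance from the singular set, and $\kappa=1$.
\end{itemize}
The flat cones have no rates in $(-7,0)$, and $\delta-1$ is not an odd rate of the Fubini--Study cone. The theory of Lockhart--McOwen \cite{LM} therefore gives the following two facts.
\begin{enumerate}
\item[(F1)] On each model space $L$ is Fredholm. An element $u$ of the annihilator of its image satisfies $L^*u=0$ and $u=O(\kappa^{-1}\rho^{-6})$.
\item[(F2)] Suppose that $L^*u=0$ and $u=O(r^\lambda)$ near a conical point, and let $\lambda'$ be the least even rate with $\lambda'\ge\lambda$. Then $u=u^{(\lambda')}+O(r^{\lambda'+e})$ for some $e>0$, where $u^{(\lambda')}$ is a solution on the cone of rate $\lambda'$, possibly zero.
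\end{enumerate}

Fix a function $\eta$ with $\int_Z\eta\ne0$, compactly supported in the smooth part of $Z$. Let $N\in\{3,4\}$ be the rank.

\begin{lemma}\label{ontoflat}
For the trivial connection, $L$ is surjective on each ALE manifold, and $(c,a)\mapsto La+(c\eta,0)$, with $c\in\mathfrak u(N)$, is surjective on $Z$.
\end{lemma}

\begin{proof}
Let $u$ be as in (F1). The metrics are Ricci-flat, so $\nabla^*\nabla u=0$. On an ALE manifold $u$ decays, and hence vanishes.

On $Z$, (F2) shows that $u$ is bounded, so it is smooth in the orbifold sense, and therefore parallel. Since $Z$ has no parallel two-forms, $u$ is a constant in $\mathfrak u(N)$. If $u$ also annihilates all $(c\eta,0)$, it is zero.
\end{proof}

We shall use convolution with the Bochner--Martinelli kernel, which has size $r^{-7}$ on $\C^4$. For $1<m<8$, it takes forms which are $O(r^{-m})$ at the origin or at infinity to forms which are $O(r^{1-m})$ there. It inverts $\db$ on closed forms of positive degree.

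\begin{lemma}\label{ontoC}
The operator $L_{A_1}$ is surjective on $\C^4$.
\end{lemma}

\begin{proof}
Let $u=O(r^{-6})$ be an even solution of $Du=0$. Its components of degrees $0$ and $4$ are harmonic and decay, so they vanish. Thus $u$ is a $(0,2)$-form with $\db u=\db^*u=0$.

At infinity, the eigenvalues of the Hermitian metric on $\cO^4$ lie between $C^{-1}r^{-2}$ and $Cr^{2/3}$. So its norm on $\End\cO^4$ and the Euclidean norm differ by a factor of at most $Cr^{4/3}$. In the Euclidean norm, $u=O(r^{-14/3})$, and hence $u=\db\psi$ with $\psi=O(r^{-11/3})$. In the Hermitian norm, $|\psi|\le Cr^{-7/3}$. Integration by parts gives
\[
\int_{r\le r_0}|u|^2\le Cr_0^{7-6-7/3},
\]
which tends to zero as $r_0\to\infty$.
\end{proof}

For $W^*$ we need a $\db$-lemma with control at $p$. Let $\mathcal F$ be a holomorphic bundle on $W$ with a smooth metric. A smooth $\mathcal F$-valued form on $W^*$ has \emph{order $m$} if it is $O(r^{-m})$ at $p$. No condition is imposed at infinity. We regard $\cE^*\otimes\mathcal F$ as a subbundle of $\cB^*\otimes\mathcal F$.

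Choose a smooth map $\varsigma:\cB\to\cA$ over $W^*$ with $\varsigma j=1$. We take it equal to $\bar x/r^2$ near $p$, and to $(0,0,0,1/y)$ near infinity. It has order one, and is holomorphic near infinity.

\begin{lemma}\label{dbar}
\begin{enumerate}
\item[(i)] Suppose that $q\ge1$, $H^q(W,\mathcal F)=0$ and $1<m<7$. Then every closed $\mathcal F$-valued $(0,q)$-form of order $m$ has a $\db$-primitive of order $m-1$.
\item[(ii)] The same conclusion holds for forms with values in $\cE^*\otimes\mathcal F$, provided that $q\ge2$, $3<m<7$ and
\[
H^q(W,\cB^*\otimes\mathcal F)=H^{q-1}(W,\cA^*\otimes\mathcal F)=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) As $m<7$, the given form $\alpha$ is closed as a current on $W$. Cut it off near $p$, convolve with the Bochner--Martinelli kernel, and cut off again. This gives $\psi$ of order $m-1$ such that $\alpha-\db\psi$ is smooth on $W$. That form is closed, so it has a smooth primitive.

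(ii) By (i), $\alpha=\db\psi$, where $\psi$ has values in $\cB^*\otimes\mathcal F$ and order $m-1$. The form $\psi j$ is closed and has order $m-2$. By (i) again, $\psi j=\db\psi'$ with $\psi'$ of order $m-3$. Then $\psi-\db(\psi'\varsigma)$ is a primitive of order $m-1$ which annihilates $j$.
\end{proof}

\begin{proposition}\label{ontoW}
On $W^*$, the operator $(\xi,a)\mapsto L_Aa+J_A\xi$ is surjective for $A=A_W\oplus d$ and for $A=A_W$.
\end{proposition}

\begin{proof}
The operator for $A_W$ is a direct summand of the operator for $A_W\oplus d$, so we treat the latter. Its image is closed by (F1). Let $u$ be a real element of the annihilator. Then $Du=0$, with $u=O(r^{-6-\delta})$ at $p$ and $u=O(R^{-6})$ at infinity. We show that $u=0$.

\emph{Step 1: $u$ has degree two.}
By (F2), the choice of $\delta$ and Proposition \ref{rates}, we have $u=u^{(-6)}+O(r^{-6+e})$, where $u^{(-6)}$ has degree two. So the components of $u$ of degrees $0$ and $4$ are $O(r^{-6+e})$. Their lengths are subharmonic and tend to zero at infinity. By the maximum principle, they lie below every positive multiple of the Green function with pole at $p$, and so they vanish.

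Thus $u$ is a $(0,2)$-form with $\db u=\db^*u=0$. Viewed in $\Omega^2_7$, it satisfies $d_A^*u=0$.

\emph{Step 2: the terms of rates $-6$ and $-5$ vanish.}
Since $u$ annihilates $J_A\xi$, equation \eqref{J} and Stokes' theorem give
\[
\lim_{r_0\to0}\int_{r=r_0}\langle u,dr\wedge\iota_\Xi F_A\rangle=0 .
\]
For $\xi=(0,b)$, this limit is a non-zero multiple of the pairing \eqref{pair} of $u^{(-6)}$ with $\iota_{bx}F_\diamond$. By Proposition \ref{rates}, these forms span the solutions of rate $-1$. Hence $u^{(-6)}=0$.

Now $u=u^{(-5)}+O(r^{-5+e})$. Taking $\xi=(v,0)$, we find in the same way that $u^{(-5)}=0$.

\emph{Step 3: the term of rate $-14/3$ vanishes.}
This term has one component in $\cQ^*$ and one in $\cQ$. They are conjugate because $u$ is real. Let $u'$ be the $\cE^*$-component of $u$.

The section $z_0$ is a holomorphic map $\cA\to\cO$ with $z_0(p)\ne0$. Put $\tilde\beta=\db(z_0\varsigma)$. It annihilates $j$, so it is a closed $(0,1)$-form with values in $\cE^*$. It vanishes near infinity and equals $z_0\beta$ near $p$. Therefore
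\[
0=\int_{r\ge r_0}\big(\langle\db\tilde\beta,u'\rangle-\langle\tilde\beta,\db^*u'\rangle\big)
\]
equals a boundary term. As $r_0\to0$, this tends to a non-zero multiple of the pairing of $\beta$ with the leading term of $u'$. So $u^{(-14/3)}=0$. By (F2) and Proposition \ref{rates}, we conclude that $u=O(r^{-2})$.

\emph{Step 4: $u$ is exact.}
By reality, it is enough to show that the components of $u$ in $\cO$, $\cE^*$ and $\End\cE$ vanish. From now on $u$ denotes one of these three. Near $p$, the Hermitian norm on $\cE^*$ is comparable to $r^{-1/3}$ times the norm induced from $\cB^*$. On $\End\cE$, the Hermitian norm is comparable to the induced norm. In each case $u$ has order $7/2$.

For $\cO$ and $\cE^*$, Lemma \ref{dbar} and \eqref{coh} give a primitive of order $5/2$.

For $\End\cE$, use $\varsigma$ to lift $u$ to a form $\tilde u$ of order $7/2$ with values in $\cE^*\otimes\cB$. Then $\db\tilde u=j\alpha$, where $\alpha$ is a closed $(0,3)$-form of order $11/2$ with values in $\cE^*\otimes\cA$. We have
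\[
\cB^*\otimes\cA=\cO(-1)^3\oplus\cO(4),
\]
which has no $H^3$ by \eqref{coh}. So Lemma \ref{dbar}(ii) gives $\alpha=\db\alpha'$ with $\alpha'$ of order $9/2$. The form $\tilde u-j\alpha'$ is closed and has order $7/2$. By Lemma \ref{dbar}(ii) and \eqref{coh}, it has a primitive of order $5/2$, which we project to $\End\cE$.

In all three cases $u=\db\psi$, with $|\psi|\le Cr^{-3}$ near $p$ in the Hermitian norm.

\emph{Step 5: $u$ vanishes.}
Let $u^\dagger$ be the $(4,2)$-form with values in the dual bundle such that $u\wedge u^\dagger=|u|^2d\mathrm{vol}$. It is $\db$-closed and is $O(R^{-6})$.

Near infinity the bundles are trivial, so we may lift $u^\dagger$ to the exterior of a ball in $\C^4$. Cut it off there. The resulting $\db$-error has compact support, and is removed by a compactly supported correction because $H^3_c(\C^4,\cO)=0$. Convolving and averaging over $\Z_4$, we find $\psi_\infty=O(R^{-5})$, supported away from $p$, such that $u^\dagger-\db\psi_\infty$ vanishes near infinity. Hence
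\[
\int_{W^*}|u|^2=\int_{W^*}u\wedge(u^\dagger-\db\psi_\infty)=\int_{W^*}\db\psi\wedge(u^\dagger-\db\psi_\infty)=0 .
\]
The boundary term in the first equality is at most $CR^{7-6-5}$. In the last equality it is at most $Cr^{7-3-2}$. Both tend to zero.
\end{proof}

\subsection{The uniform estimate}

Let $A=A_{T,s}$. For $\zeta=(\xi,c,a)$, put $\|\zeta\|=|\xi|+|c|+\|a\|_1$ and
\[
\mathbf L\zeta=L_Aa+J_A\xi+(T^{-2}c\eta,0).
\]

\begin{proposition}\label{inverse}
For large $T$ and small $s\ge0$, the operator $\mathbf L$ has a right inverse $\mathbf Q$ with $\|\mathbf Qf\|\le C\|f\|_0$.
\end{proposition}

\begin{proof}
Cut $M$ along $\{r=\sqrt s\}$ and along $\{R=\sqrt T\}$ in each neck, and write $f=\sum f_i$ accordingly. Each $f_i$ lives on a model space: $\C^4$ scaled by $s$, $W^*$, another ALE manifold, or $Z$ scaled by $T$.

The operators of Lemmas \ref{ontoflat} and \ref{ontoC} and Proposition \ref{ontoW} have bounded right inverses. Their norms are unchanged by the scalings. On $Z$ the norms \eqref{norms} are scale-invariant, and on $\C^4$ both are multiplied by the same factor $s^{-\delta}$. Applying these inverses to the $f_i$ gives forms $a_i$, a parameter $\xi$ from $W^*$, and a constant $c$ from $Z$.

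Choose functions $\chi_i$ which equal one on the $i$-th piece, and fall to zero within the adjacent regions
\[
s^{3/4}\le r\le s^{1/4},\qquad T^{1/4}\le R\le T^{3/4}.
\]
Taking them to depend on $\log r/\log s$ and $\log R/\log T$, we have $\rho|d\chi_i|=o(1)$. Put $\mathbf Q_0f=(\xi,c,\sum\chi_ia_i)$.

On the support of $\chi_i$, the weights are comparable to those of the model. There, $\Omega_T$ differs from the model structure by $o(1)$ in the scale-invariant $C^1$ norm, and $A$ differs from the model connection by $o(1)/\rho$. This follows from Section 2.3, \eqref{AW} and \eqref{A1}. We identify the two bundles $\Lambda^2_7$ by orthogonal projection. Thus $\mathbf Q_0$ is uniformly bounded.

The difference $\mathbf L\mathbf Q_0f-f$ has three kinds of terms:
\begin{itemize}
\item terms containing $d\chi_i$, whose norms are $o(1)\|f\|_0$;
\item the differences between $L_A$ and the model operators, whose norms are also $o(1)\|f\|_0$;
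\item the difference between $J_A\xi$ and the cut-off of the model term $J_{A_W}\xi$. It is supported in $\{r\le2\sqrt s\}$ and bounded by $C|\xi|r\rho^{-2}$, so its norm is at most $Cs^{(1-\delta)/2}\|f\|_0$.
\end{itemize}
Hence $\mathbf L\mathbf Q_0=1+o(1)$, and we take $\mathbf Q=\mathbf Q_0(\mathbf L\mathbf Q_0)^{-1}$.
\end{proof}

\section{Construction}

We can now prove the main result.

\begin{theorem}\label{main}
Let $M$ be as in Section 2. There is $\varepsilon>0$ such that, for all sufficiently large $T$, some torsion-free $Spin(7)$-structure is $\varepsilon$-close to $\Omega_T$, and every $Spin(7)$-structure $\Omega$ which is $\varepsilon$-close to $\Omega_T$ has the following properties.
\begin{enumerate}
\item[(a)] There are a point $q\in M$ and an $\Omega$-instanton on a Hermitian bundle of rank three over $M\setminus\{q\}$, with a conical singularity modelled on $A_\diamond$. The bundle does not extend over $q$, even topologically.
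\item[(b)] There are a point $q'\in M$ and a sequence of smooth irreducible $\Omega$-instantons $A^{(i)}$ on a fixed Hermitian bundle of rank four over $M$, which converges smoothly on compact subsets of $M\setminus\{q'\}$, up to bundle isomorphisms. The limit $A^{(\infty)}$ has a conical singularity at $q'$ modelled on $A_\diamond\oplus d$. Moreover,
\[
|F_{A^{(i)}}|^2\,d\mathrm{vol}\to|F_{A^{(\infty)}}|^2\,d\mathrm{vol}
\]
as measures on $M$.
\end{enumerate}
\end{theorem}

The existence of the torsion-free structure is Lemma \ref{close}. We solve the equation in Section 6.1, and study the solutions in Section 6.2.

\subsection{Solving the equation}

With $A=A_{T,s}$, consider the map
\[
\mathbf F(\xi,c,a)=\Big(d_A^*a+T^{-2}c\eta,\ P(\Phi_\xi^*\Omega)(F_A+d_Aa+a\wedge a)\Big).
\]
If $\mathbf F(\xi,c,a)=0$, then $A+a$ is a $\Phi_\xi^*\Omega$-instanton. The constant $c$ affects only the gauge condition.

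\begin{lemma}\label{nonlin}
For small $\varepsilon$ and $\|\zeta\|$, we have
\[
\|\mathbf F(0)\|_0\le C\varepsilon+o(1),\qquad\|d\mathbf F_\zeta-\mathbf L\|\le C(\varepsilon+\|\zeta\|).
\]
\end{lemma}

\begin{proof}
Consider the endomorphisms
\[
\tau_1=P(\Phi_\xi^*\Omega)-\pi_7,\qquad\tau_2=\partial_\xi P(\Phi_\xi^*\Omega)-\dot P .
\]
They are bounded by $C(\varepsilon+|\xi|)$ in $C^0(M)$ and in $C^1(U)$. By \eqref{normal}, both vanish at $p$. So they are bounded by $C(\varepsilon+|\xi|)r$ on $U$. Proposition \ref{error} then gives
\[
\|\tau_1F_A\|_0+\|\tau_2F_A\|_0\le C(\varepsilon+|\xi|),
\]
and hence the first inequality.

The only non-zero component of $(d\mathbf F_\zeta-\mathbf L)(\dot\xi,\dot c,\dot a)$ is
\[
\tau_2(\dot\xi)F_A+\partial_{\dot\xi}P(\Phi_\xi^*\Omega)(d_Aa+a\wedge a)+\tau_1d_A\dot a+P(\Phi_\xi^*\Omega)[a\wedge\dot a].
\]
The second inequality follows from \eqref{sob}.
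\end{proof}

Fix $\varepsilon$ small, then $T$ large, and let $s\geq 0$ be small. By Proposition \ref{inverse} and Lemma \ref{nonlin}, the map
\[
f\mapsto f-\mathbf F(\mathbf Qf)
\]
has Lipschitz constant at most $\frac12$ on the ball of radius $2\|\mathbf F(0)\|_0$, and so maps this ball to itself. Its fixed point gives a solution $\zeta_s=(\xi_s,c_s,a_s)$ of $\mathbf F=0$, with
\begin{equation}\label{bound}
\|\zeta_s\|\le C\varepsilon+o(1).
\end{equation}

\subsection{Regularity and the limit}

From now on $T$ and $\Omega$ are fixed, and constants may depend on them but not on $s$.

Since $\Phi_{\xi_s}^*\Omega$ is close to $\Omega_T$, the equation $\mathbf F=0$ is a semilinear elliptic system for $a_s$ with smooth coefficients. The solution lies in $W^{1,10}_{\rm loc}\subset C^0$, so it is smooth. On $U$, the inhomogeneous term $P(\Phi_{\xi_s}^*\Omega)F_A$ is $O(\rho^{\delta-2})$, uniformly in $s$. Interior estimates on balls of radius comparable to $\rho$, together with \eqref{sob} and \eqref{bound}, give
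\begin{equation}\label{decay}
|\nabla_A^ka_s|\le C_k\,\rho^{\delta-1-k}\quad\text{on }U .
\end{equation}
The derivatives of $a_s$ are also uniformly bounded outside $U$. The push-forward of $A_{T,s}+a_s$ by $\Phi_{\xi_s}$ is an $\Omega$-instanton.

\begin{proof}[Proof of Theorem \ref{main}]
(a) Take $s=0$ and $q=\Phi_{\xi_0}(p)$. By \eqref{AW}, \eqref{normal} and \eqref{decay}, the instanton has a conical singularity modelled on $A_\diamond$. On a small sphere around $q$, its bundle is the non-trivial bundle $\cQ|_{S^7}$.

(b) Choose positive numbers $s_i\to0$, and let $A^{(i)}$ be the resulting smooth instantons. After passing to a subsequence, $\xi_{s_i}$ converges to some $\xi_\infty$, and $a_{s_i}$ converges smoothly on compact subsets of $M\setminus\{p\}$ to a form $a_\infty$. By \eqref{decay}, $a_\infty=O(r^{\delta-1})$. Hence $A^{(i)}$ converges to the push-forward of $(A_{T,0}\oplus d)+a_\infty$. This instanton has the stated singularity at $q'=\Phi_{\xi_\infty}(p)$.

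Before pushing forward, the curvatures are bounded by $Cr^{-2}$ on $U$, uniformly in $i$. Since $r^{-4}$ is integrable in dimension eight, dominated convergence gives the convergence of the energy measures.

It remains to prove irreducibility for large $i$. Otherwise, along a subsequence, the connections have parallel trace-free endomorphisms of length one. Rescale $U$ by $1/s_i$. By \eqref{decay}, the rescaled forms $a_{s_i}$ are at most $Cs_i^\delta$ on compact subsets of $\C^4$. So the rescaled connections converge to $A_1$. In the limit we obtain a non-zero parallel trace-free endomorphism for $A_1$, contradicting Section 4.1(B).
\end{proof}

\section{Example}

We use Joyce's hypersurface \cite{J1}
\[
Y=\{z_0^{12}+z_1^{12}+z_2^{12}+z_3^{12}+z_4^3+z_5^3=0\}\subset\PP^5_{1,1,1,1,4,4}.
\]
It is a Calabi--Yau four-orbifold with $h^{2,0}=0$ and simply-connected smooth locus. It has three singular points of type $\C^4/\Z_4$, namely
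\[
p_1=[0,0,0,0,1,-1],\qquad p_\pm=[0,0,0,0,1,e^{\pm i\pi/3}].
\]

\paragraph{The involution.}
Define
\[
\sigma[z_0,\dots,z_5]=[\bar z_1,-\bar z_0,\bar z_3,-\bar z_2,\bar z_4,\bar z_5].
\]
At a fixed point there is $\lambda\in\C^*$ with $\bar z_1=\lambda z_0$ and $-\bar z_0=\lambda z_1$. This forces $z_0=z_1=0$, and in the same way $z_2=z_3=0$. So $\sigma$ fixes only $p_1$, and exchanges $p_+$ with $p_-$. As in \cite[Proposition 5.2]{J1}, $Y$ has a Calabi--Yau structure whose $Spin(7)$-structure is $\sigma$-invariant. The assumptions of Section 2.2(A) are therefore satisfied.

\paragraph{The holonomy.}
Resolve the image of $p_\pm$ in $Z$ with $W$, and the image of $p_1$ with $X_2$. The resulting manifold $M$ is diffeomorphic to the one obtained by applying Joyce's construction, with $X_2$, to the blow-up of $Y$ at $p_+$ and $p_-$. That blow-up satisfies \cite[Condition 5.1]{J1}. Hence $M$ is simply-connected and admits holonomy $Spin(7)$ \cite[Section 5]{J1}. By the topological criterion of Section 2.1, every torsion-free structure on $M$ has holonomy $Spin(7)$. Theorem \ref{main} now gives the following.

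\begin{corollary}\label{cor}
There is a compact Riemannian 8-manifold with holonomy $Spin(7)$ which carries a finite-energy $Spin(7)$-instanton with exactly one non-removable singular point. It also carries a sequence of smooth irreducible $Spin(7)$-instantons which converges, with no loss of energy, to an instanton with exactly one non-removable singular point. Both statements remain true for every sufficiently $C^3$-small perturbation of the $Spin(7)$-structure.
\end{corollary}

\end{document}
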